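\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rank}

\title[The odd order theorem]{The Odd Order Theorem for Semisimple Hopf Algebras and Fusion Categories}
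\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\thanks{MSC (2020): 16T05, 18M20}
\begin{abstract}
It is shown that every fusion category of odd Frobenius--Perron dimension is solvable. This proves a conjecture of Czenky and Plavnik and extends the Feit--Thompson theorem to semisimple Hopf algebras. In particular, a nontrivial semisimple Hopf algebra of odd dimension has a Hopf subalgebra and a Hopf quotient of prime dimension. If it is factorizable, it has a normal Hopf subalgebra of prime dimension.
\end{abstract}
\maketitle

\section*{Introduction}

This paper proves that the representation category of a semisimple Hopf algebra of odd dimension is solvable. The same is proved for every fusion category of odd dimension (Theorem \ref{main}).

For a finite group $G$ of odd order, Burnside observed that no nontrivial irreducible character is real, and Feit and Thompson \cite{FT} proved that $G$ is solvable. For a semisimple Hopf algebra $H$, Burciu \cite{Bu} introduced the kernel and the center of a character, and identified the normal Hopf subalgebras with the kernels of the characters that are central in $H^*$. This leaves open the question of when the dimension of $H$ forces any such structure to exist. Normality itself is not preserved by twisting: Galindo and Natale \cite{GN} found simple Hopf algebras of dimension $p^2q^2$ which are twists of supersolvable group algebras. A notion of solvability that is preserved by twisting was introduced by Etingof, Nikshych and Ostrik \cite{ENO2}, who proved the analogue of Burnside's $p^aq^b$ theorem for it.

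The analogue of the Feit--Thompson theorem was conjectured by Czenky and Plavnik \cite[Conjecture 1.2]{CP}; see also \cite[Conjecture 10.15]{BP}. By \cite[Proposition 7.1]{NP} it is equivalent to the odd dimensional case of the question whether all weakly integral fusion categories are weakly group-theoretical \cite[Question 2]{ENO2}. It is also equivalent to the statement that every nontrivial modular category of odd dimension has a nontrivial invertible object. In this form it had been verified up to rank $25$ \cite{CP, CGP, ABPP, DP}.

Section \ref{traces} recalls the Hodge grading that Godfard \cite{G1} constructed on the spaces of conformal blocks of a modular category, and uses it to attach a graded trace to an automorphism of a curve.

Section \ref{unitary} contains the main step, and Burnside's observation is its starting point. Since there are no nontrivial self-dual simple objects, certain graded traces on hyperelliptic curves form a unitary matrix of Laurent polynomials. Such a matrix is constant. This gives congruences modulo every power of $2$, which force the Hodge grading to be trivial. Hence the braid group representations of a modular category of odd dimension are unitary.

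In Section \ref{finite} these representations are shown to be $p$-adically bounded for every $p$, so that they have finite image. Finiteness of these images is the property F of Naidu and Rowell \cite{NR}, which is known for weakly group-theoretical categories \cite{GrN}. Section \ref{simple} shows that a simple integral modular category with this property is pointed. The last section deduces solvability and gives the consequences for Hopf algebras.

The proof uses Godfard's theorem, the theory of harmonic maps to buildings, the Feit--Thompson theorem and the classification of finite simple groups. In particular it does not give a new proof for groups.

The ground field is $\C$, and the terminology for tensor categories follows \cite{EGNO}. The dimension of a fusion category means its Frobenius--Perron dimension, and ``odd'' means an odd integer. An integral fusion category is given the spherical structure for which $d_X=\dim X$ is the Frobenius--Perron dimension of $X$. The double braiding of $X\ot Y$ is denoted by $m_{X,Y}$, the pure braid group by $PB_n$, and the group of $n$-th roots of unity by $\mu_n$.

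\section{Graded traces}\label{traces}

\subsection{}\label{odd}
Let $\cC$ be a modular category of odd dimension. Then $\cC$ is integral \cite[Corollary 3.11]{GeN}, its only self-dual simple object is $\one$ \cite[Corollary 8.2]{NS}, and the order $r$ of its twist is odd \cite[Theorem 5.1]{E}. Up to and including Proposition \ref{congr} we also assume that $\cC$ has trivial central charge. This holds for every category of the form $\cC\boxtimes\cC^{\mathrm{rev}}$.

\subsection{}\label{mf}
A \emph{labelled curve} is a stable pointed complex curve $\Sigma$, not necessarily connected, with an element of $\Irr(\cC)$ attached to each marked point. Automorphisms may permute the marked points but must preserve the labels.

We use the modular functor $V$ of $\cC$ \cite{BK, Tu} in the geometric form of \cite{G1}, which is summarized in \cite[Section 2]{G2}. It consists of local systems on the moduli stacks of $r$-twisted stable curves. The fiber over $\Sigma$ is written $V(\Sigma)$. It is acted on by an extension of $\Aut(\Sigma)$ by a product of copies of $\mu_r$, one for each node and each marked point.

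Write $V(a_1,\dots,a_s)$ for the space of a smooth curve of genus $0$ with labels $a_1,\dots,a_s$. The space $V(a,b)$ is also defined; it is a line if $b=a^*$ and is zero otherwise. The functor $V$ takes disjoint unions to tensor products and is equivariant for renumbering the points. A point labelled $\one$ may be erased. If $\Sigma'$ is the normalization of $\Sigma$ at a node, there is a gluing isomorphism
\[
V(\Sigma)\cong\bigoplus_{a\in\Irr(\cC)}V(\Sigma';a,a^*)\ot V(a,a^*)^*,
\]
where $a$ and $a^*$ label the two branches.

\begin{thm}[Godfard {\cite[Section 1.3]{G1}}]\label{godfard}
The local systems $V$ carry polarizable complex variations of Hodge structure, with rational Hodge degrees, which are preserved by the gluing, erasing and renumbering isomorphisms. Any two such structures differ by a shift: for some function $\delta$ on $\Irr(\cC)$ with $\delta(\one)=0$, the degrees on a curve with labels $a_i$ differ by $\sum_i\delta(a_i)$.
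\end{thm}

Each variation has a fixed weight, so we record only the first Hodge degree and write $V(\Sigma)=\bigoplus_pV(\Sigma)^p$.

Let $\overline\Sigma$ be the complex conjugate curve with the dual labels. There is a flat perfect pairing between $V(\Sigma)$ and $V(\overline\Sigma)$. It is compatible with the isomorphisms of \ref{mf} up to a nonzero scalar on each summand (see \cite[Chapter V]{Tu} and \cite{AP}).

\begin{lem}\label{norm}
The Hodge structure can be chosen so that each $V(a,a^*)$ has degree $0$ and the pairing identifies $V(\overline\Sigma)^p$ with the dual of $V(\Sigma)^p$.
\end{lem}
\begin{proof}
The first condition is obtained by the shift $\delta(a)=-\frac12\deg V(a,a^*)$. Define a second grading on $V(\Sigma)$ by placing the dual of $V(\overline\Sigma)^p$ in degree $p$. Dualizing reverses the direction of Griffiths transversality, and so does pulling back along the antiholomorphic map $\Sigma\mapsto\overline\Sigma$. Hence the second grading is again a Hodge structure on the modular functor. By Theorem \ref{godfard} it is the shift of the first by some $\delta$. Both put $V(a,a^*)$ in degree $0$, so $\delta(a^*)=-\delta(a)$. The shift of the first grading by $\delta/2$ now has both properties.
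\end{proof}

\subsection{}\label{ring}
Fix such a structure. By gluing, all degrees lie in $\frac1M\Z$ for one integer $M$. Put $\Lambda=\Z[u^{\pm1/M}]$, and let $\psi$ be the endomorphism $u^p\mapsto u^{2p}$ of $\Lambda$. Write $\dim_u$ for graded dimension and put $N_{abc}=\dim_uV(a,b,c)$. By Lemma \ref{norm} one has $N_{a^*b^*c^*}=N_{abc}$.

Let $A$ be the free $\Lambda$-module on $\Irr(\cC)$ with the product $ab=\sum_cN_{abc^*}\,c$, and let $\epsilon:A\to\Lambda$ be the coefficient of $\one$. The gluing isomorphisms show that $A$ is a commutative associative ring, that $\epsilon(ab)=\delta_{a^*,b}$, and that
\[
\epsilon(a_1\cdots a_s)=\dim_uV(a_1,\dots,a_s).
\]
This graded fusion ring appears in \cite{G1} and \cite{BFM}.

\subsection{}\label{rules}
Let $g$ be an automorphism of a labelled curve $\Sigma$ whose order is a power of $2$. Since $r$ is odd, Sylow's theorem shows that $g$ has a lift $\tilde g$ of the same order to the extension in \ref{mf}, unique up to conjugacy. Define
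\[
t(\Sigma,g)=\sum_pu^p\,\Tr\big(\tilde g\,|\,V(\Sigma)^p\big).
\]
These traces behave like an equivariant two dimensional field theory in the sense of Turaev \cite{Tu2}. We need the following rules.
\begin{enumerate}
\item[(T1)] $t(\Sigma,g)$ is constant in a connected family of pairs $(\Sigma,g)$.
\item[(T2)] Let $\Sigma'$ be the normalization of $\Sigma$ at a $g$-stable set of nodes. Then $t(\Sigma,g)=\sum t(\Sigma',g)$, where the sum is over the $g$-invariant labellings of the new points which give dual labels to the two branches of each node.
\item[(T3)] $t$ is multiplicative on disjoint unions of $g$-stable curves, and an orbit labelled $\one$ may be erased. If $g$ is the flip of $\Sigma\sqcup\Sigma$, then $t=\psi(\dim_uV(\Sigma))$.
\item[(T4)] $t(\overline\Sigma,\bar g)=\overline{t(\Sigma,g)}$, where the bar conjugates the coefficients and fixes $u$.
\end{enumerate}
Rule (T1) holds because a bundle automorphism of finite order has locally constant trace. In (T2), $\tilde g$ permutes the summands of the gluing decomposition, and only the invariant ones contribute. The lines $V(a,a^*)^*$ have degree $0$ and contribute no scalar. Indeed, a power of $\tilde g$ that fixes both branches of a node acts on its line through $\mu_r$, hence trivially. If some power exchanges the branches, then $a=a^*$, so $a=\one$. Rule (T3) follows from \ref{mf}, and (T4) from Lemma \ref{norm}.

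\section{Unitarity in odd dimension}\label{unitary}

\subsection{}\label{curve}
Let $m\geq4$ be a power of $2$ and let $\zeta$ be a primitive $m$-th root of unity. Consider the smooth projective curve
\[
\Gamma:\quad y^2=x(x^{m/2}-1),\qquad\text{with}\qquad g(x,y)=(\zeta^2x,\zeta y).
\]
The automorphism $g$ has order $m$. It fixes the point $0=(0,0)$, where it multiplies the local coordinate $y$ by $\zeta$. It also fixes the unique point $\infty$ at infinity, where it multiplies the local coordinate $x^{m/4}/y$ by $-\zeta^{-1}$. Label $0$ by $a$ and $\infty$ by $b^*$, and denote the resulting trace $t(\Gamma,g)$ by $U_{ab}$.

\begin{prop}\label{unit}
One has $U_{\one\one}\neq0$, and $U_{\one a}=U_{a\one}=0$ for $a\neq\one$.
\end{prop}
\begin{proof}
Consider the family of curves
\[
D_\lambda:\quad y^2=x(x^{m/2}-1)(x^{m/2}-\lambda),
\]
with $g$ given by the same formula, $0$ labelled by $a$, and $\infty$ labelled by $c^*$. We compute $t(D_\lambda,g)$ in two limits.

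As $\lambda\to\infty$ the curve breaks into two components. The one on which $x$ stays bounded is $(\Gamma,g)$. On the other use the coordinate $x'=\lambda^{2/m}/x$ and a suitable multiple $y'$ of $y\,x'^{\,m/2+1}$. Its equation is $y'^2=x'(x'^{\,m/2}-1)$, and $g$ acts by $(x',y')\mapsto(\zeta^{-2}x',\zeta^{-1}y')$. So this component is $(\overline\Gamma,\bar g)$, and the two components meet at their points at infinity. By (T1)--(T4),
\[
t(D_\lambda,g)=\sum_bU_{ab}\overline{U_{cb}}.
\]

At $\lambda=1$ the curve is $y^2=x(x^{m/2}-1)^2$. Its normalization is $\PP^1$, with the coordinate $z=y/(x^{m/2}-1)$, and $g$ acts by $z\mapsto\zeta z$. The nodes identify $z$ with $-z$ for $z\in\mu_m$. An invariant labelling of $\mu_m$ is constant, so its value is self-dual and therefore equal to $\one$. After erasing these points we are left with $V(a,c^*)$. Hence $t(D_\lambda,g)=\delta_{a,c}$.

Thus the matrix $U$ is unitary for every real $u>0$. Its entries are Laurent polynomials in $u^{1/M}$ which are bounded on $(0,\infty)$. So they are constants, and they lie in $\Z[\zeta]$.

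Modulo $1-\zeta$, the entry $U_{\one\one}$ is congruent to $\dim V(\Gamma)$, with both labels equal to $\one$. Degenerating $\Gamma$ completely expresses this dimension as a sum, over the labellings of a trivalent graph, of products of fusion coefficients. Dualizing all labels preserves each term and fixes only the trivial labelling, which contributes $1$. So the dimension is odd and $U_{\one\one}\neq0$.

The identity $\sum_b|U_{\one b}|^2=1$ is preserved by the Galois group of $\mathbb Q(\zeta)$. Hence all conjugates of the nonzero algebraic integer $U_{\one\one}$ have modulus at most $1$, and so $|U_{\one\one}|=1$. By unitarity the other entries of its row and column vanish.
\end{proof}

\begin{cor}\label{sign}
Let $\Sigma$ be $\PP^1$ with $0$ and $\infty$ labelled by $\one$, and with $k\geq1$ orbits of $\mu_m$ in $\C^\times$ labelled by $a_1,\dots,a_k$. Then the rotations by $\zeta$ and by $-\zeta$ have the same graded trace: $t(\Sigma,\zeta)=t(\Sigma,-\zeta)$.
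\end{cor}
\begin{proof}
On $\Gamma$, label $0$ and $\infty$ by $\one$, and label $k$ free orbits of $g$ by $a_1,\dots,a_k$. The space of such configurations is connected, so the trace of $g$ does not depend on the orbits chosen.

Let all the orbits tend to $0$ at the same rate. In the limit a copy of $\PP^1$ carries these orbits, and $g$ rotates it by $\zeta$. By Proposition \ref{unit} only the label $\one$ at the node contributes, so the trace is $t(\Sigma,\zeta)U_{\one\one}$. If the orbits tend to $\infty$ instead, the same argument with the coordinate $y/x^{m/4}$ gives $U_{\one\one}\,t(\Sigma,-\zeta)$.
\end{proof}

\begin{prop}\label{congr}
Let $x=a_1\cdots a_s\in A$ be a product of $s\geq2$ simple objects, and let $n\geq2$ be a power of $2$. Then
\[
\epsilon(x^n)\equiv\psi\big(\epsilon(x^{n/2})\big)\pmod{n\Lambda}.
\]
\end{prop}
\begin{proof}
Let $\Sigma$ be $\PP^1$ with $0$ and $\infty$ labelled by $\one$, and with $s$ free orbits of $\mu_n$ labelled by $a_1,\dots,a_s$. The function $f(\zeta)=t(\Sigma,\zeta)$ is the character of a graded representation of $\mu_n$. Therefore
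\[
\sum_{\zeta\in\mu_n}\zeta^{-1}f(\zeta)\in n\Lambda.
\]
By Corollary \ref{sign} the terms with $\zeta\neq\pm1$ cancel in pairs. Hence $f(1)\equiv f(-1)$ modulo $n\Lambda$. Clearly $f(1)=\epsilon(x^n)$.

To compute $f(-1)$, let one point of each marked pair $\{z,-z\}$ tend to $1$, so that the other tends to $-1$. In the limit two rational components are attached at $\pm1$ and are exchanged. Each of them carries every label $a_i$ exactly $n/2$ times. An invariant labelling of the nodes gives the middle component the space $V(\one,\one,b,b)$, which vanishes unless $b=b^*$, that is, unless $b=\one$. By (T2) and (T3), $f(-1)=\psi(\epsilon(x^{n/2}))$.
\end{proof}

\begin{thm}\label{unitarity}
Let $\cC$ be a modular category of odd dimension. For all objects $Y,X_1,\dots,X_n$, the representation of $PB_n$ on $\Hom(Y,X_1\ot\cdots\ot X_n)$ preserves a positive definite Hermitian form.
\end{thm}
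\begin{proof}
Replacing $\cC$ by $\cC\boxtimes\cC^{\mathrm{rev}}$, we may assume that the central charge is trivial. For a basis $(x_i)$ of $A$, let $(\gamma^{ij})$ be the inverse of the Gram matrix $(\epsilon(x_ix_j))$, and put
\[
\Theta=\sum\gamma^{ii'}\gamma^{jj'}\gamma^{kk'}\,\epsilon(x_ix_jx_k)\,\epsilon(x_{i'}x_{j'}x_{k'})\in\Lambda.
\]
This is a complete contraction of tensors, so it does not depend on the basis. Likewise its class modulo $n$ can be computed in any basis of $A/nA$ over $\Lambda/n\Lambda$. In the basis $\Irr(\cC)$ one finds
\[
\Theta=\sum_{a,b,c}N_{abc}N_{a^*b^*c^*}=\sum_{a,b,c}N_{abc}^2.
\]

Let $n\geq2$ be a power of $2$. By Proposition \ref{congr} and induction, the matrix $(\epsilon(a^nb^n))$ is congruent modulo $2$ to the permutation matrix $(\epsilon(ab))$. So it is invertible modulo every power of $2$. It follows that both $(a^n)_a$ and $(a^{n/2})_a$ are bases of $A/nA$. Compute $\Theta$ in these two bases, and apply Proposition \ref{congr} with $s=2$ and $s=3$. This gives $\Theta\equiv\psi(\Theta)$ modulo $n\Lambda$.

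Since $n$ is arbitrary, $\Theta(u)=\Theta(u^2)$, and so $\Theta$ is constant. The $N_{abc}$ have nonnegative coefficients, so each of them is constant. By gluing, every $V(\Sigma)$ is concentrated in degree $0$. A polarization of a variation with only one Hodge degree is a flat definite form. Finally, the representation in the statement is a direct sum of monodromy representations of the spaces $V(a_0,a_1,\dots,a_n)$.
\end{proof}

\section{Finiteness of the braid group images}\label{finite}

We use the harmonic maps of Gromov and Schoen \cite{GS}, through the symmetric differentials attached to them by Katzarkov \cite{Ka}, Zuo and Eyssidieux \cite{Ey}. For the following statement see \cite[Section 10]{BBT}, and also \cite[Theorems A--C]{DM}.

\begin{thm}\label{harm}
Let $K_v$ be a $p$-adic field. To a semisimple representation $\rho:\pi_1(M)\to GL_e(K_v)$, with $M$ a smooth connected projective complex variety, there are attached sections $s_k(\rho)\in H^0(M,S^k\Omega^1_M)$, $k\geq1$, depending only on the isomorphism class of $\rho$, such that:
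\begin{enumerate}
\item $s_k(\rho\oplus\rho')=s_k(\rho)+s_k(\rho')$;
\item $s_k(\phi^*\rho)=\phi^*s_k(\rho)$ if $\phi$ is a morphism of such varieties and $\phi^*\rho$ is semisimple;
\item if all $s_k(\rho)$ vanish, then $\rho$ has bounded image.
\end{enumerate}
\end{thm}

Here $s_k(\rho)=\sum_i(\partial h_i)^k$, where $h_1,\dots,h_e$ are the coordinates, in an apartment, of an equivariant pluriharmonic map to the building of norms on $K_v^e$.

\subsection{}\label{conf}
Let $\cC$ be a modular category of odd dimension. It has a split form over a number field $K$ \cite[Theorem 2.31 and Remark 2.33]{ENO1}. Fix a finite place $v$ of $K$ and an object $Y$. Let $\rho=\rho(X_1,\dots,X_n)$ be the representation of $PB_n$ on $\Hom(Y,X_1\ot\cdots\ot X_n)$, taken over $K_v$. By Theorem \ref{unitarity} its restriction to every subgroup is semisimple.

View $PB_n$ as the fundamental group of the space $F_n\subset\C^n$ of configurations of distinct points. By Selberg's lemma there is a finite Galois cover of $F_n$ on which $\rho$ has torsion free image. Let $M$ be a smooth projective compactification of this cover, with simple normal crossings boundary, which maps to $(\PP^1)^n$.

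A small loop around a boundary divisor of $M$ is sent to a product of powers of full twists on clusters of points, any two of which are nested or disjoint. These twists commute, and their images under $\rho$ have finite order. So the loop acts trivially, and $\rho$ extends to $\pi_1(M)$. By Theorem \ref{harm}(2), $s_k(\rho)$ descends to a regular symmetric differential on $F_n$ which does not depend on the choices.

Fix $k\geq1$ and $f\in\C[z]$, and put $\xi=\sum_if(z_i)\,\partial/\partial z_i$. Let $Q_n(X_1,\dots,X_n)$ be the regular function on $F_n$ obtained by evaluating $s_k(\rho)$ on $\xi$.

\begin{lem}\label{poly}
The function $Q_n(X_1,\dots,X_n)$ is a polynomial in $z_1,\dots,z_n$ of degree at most $k\deg f$. It is additive in each $X_i$ and invariant under simultaneous permutations of the $X_i$ and the $z_i$. Moreover
\begin{align*}
Q_n(X_1,\dots,X_{n-1},\one)&=Q_{n-1}(X_1,\dots,X_{n-1}),\\
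Q_n(X_1,X_2,\dots,X_n)\big|_{z_1=z_2}&=Q_{n-1}(X_1\ot X_2,X_3,\dots,X_n).
\end{align*}
\end{lem}
\begin{proof}
Additivity follows from Theorem \ref{harm}(1). The symmetry and the first formula follow from Theorem \ref{harm}(2), applied to permutations and to the map forgetting $z_n$.

Let $D\subset M$ be a boundary divisor which dominates the hyperplane $z_1=z_2$. Near a general point of $D$ there are coordinates $w,z_2,\dots,z_n$ in which $z_1-z_2$ is a power of $w$. Since $\xi$ is tangent to the hyperplane, it lifts there to a holomorphic vector field tangent to $D$. Hence $Q_n$ has no pole along the hyperplane, and its restriction is computed by $s_k(\rho|_D)$.

On a Zariski open subset of $D$, the monodromy of $\rho$ is that of $\rho(X_1\ot X_2,X_3,\dots,X_n)$ multiplied by powers of $m_{X_1,X_2}$. The latter operator has finite order and commutes with that monodromy. So the two representations agree on a finite cover, and the second formula follows.

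By symmetry $Q_n$ has no poles on $\C^n$, so it is a polynomial. By Theorem \ref{harm}(2), $s_k(\rho)$ is invariant under dilations of $\C^n$. Its coefficients are therefore homogeneous of degree $-k$, which gives the bound on the degree.
\end{proof}

\begin{prop}\label{vanish}
All the polynomials $Q_n$ are zero.
\end{prop}
\begin{proof}
Extend $Q_n$ multilinearly to the complex Grothendieck algebra of $\cC$. This algebra is commutative and semisimple, so it is enough to evaluate $Q_n$ on primitive idempotents $\alpha_1,\dots,\alpha_n$. Put $N=k\deg f$.

Suppose first that the $\alpha_i$ are not all equal, say $\alpha_1\neq\alpha_2$. Consider
\[
Q=Q_{n+N}(\alpha_1,\dots,\alpha_1,\alpha_2,\dots,\alpha_n),
\]
with $N+1$ copies of $\alpha_1$ at the beginning. Since $\alpha_1\alpha_2=0$, the polynomial $Q$ vanishes on the $N+1$ hyperplanes $z_i=z_{N+2}$, $i\leq N+1$. Its degree is at most $N$, so $Q=0$. Setting $z_1=\dots=z_{N+1}$ gives $Q_n(\alpha_1,\dots,\alpha_n)=0$.

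The primitive idempotents add up to $\one$. Hence for $n\geq 2$,
\[
Q_n(\alpha,\dots,\alpha)=Q_n(\alpha,\dots,\alpha,\one)=Q_{n-1}(\alpha,\dots,\alpha).
\]
Finally $Q_1=0$, because $PB_1$ is trivial.
\end{proof}

\begin{thm}\label{propF}
In a modular category of odd dimension, the representation of $PB_n$ on $\Hom(Y,X_1\ot\cdots\ot X_n)$ has finite image for all objects $Y,X_1,\dots,X_n$.
\end{thm}
\begin{proof}
By interpolation, every tangent vector to $F_n$ is a value of $\xi$ for some $f$. So Proposition \ref{vanish} shows that all $s_k(\rho)$ vanish, and the image is bounded at every finite place of $K$. Since $PB_n$ is finitely generated, the matrix entries are integral at all but finitely many places. Hence they have a common denominator.

Every Galois conjugate of $\cC$ is again modular of odd dimension. By Theorem \ref{unitarity} the entries are therefore bounded under every embedding $K\to\C$. Only finitely many elements of $K$ satisfy these bounds.
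\end{proof}

\section{Simple modular categories}\label{simple}

A fusion category is \emph{simple} if it has no fusion subcategories other than $\mathrm{Vec}$ and itself. We show that a simple integral modular category with finite braid group images is pointed. The proof produces braids which act nontrivially but fix almost all of the space. A finite linear group containing such elements is nearly imprimitive, and we show that this cannot happen here.

A simple module $U$ of a finite group $G$ will be called \emph{$\eta$-imprimitive} if it embeds in a $G$-module $W$ with $\dim W\leq(1+\eta)\dim U$, where $W$ is a direct sum of subspaces that are permuted by $G$ and none of which is $G$-stable. These subspaces are called \emph{blocks}. The next lemma bounds fixed spaces by generating with conjugates, as in \cite{GuS}.

\begin{lem}\label{group}
There is an absolute constant $c_0>0$ with the following property. Let $L\geq2$ and $0<\eta<1$. Let $U$ be a simple module of a finite group $G$, of dimension at most $2^L$, which is not $\eta$-imprimitive. If $g\in G$ acts nontrivially on $U$, then $\rk(g-1)\geq c_0\eta^2L^{-6}\dim U$.
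\end{lem}
\begin{proof}
We may assume that $U$ is faithful. Suppose that $\rk(g-1)=\kappa\dim U$ with $0<\kappa<c_0\eta^2L^{-6}$, where $c_0$ is small. Since $U$ is primitive, its restriction to each normal subgroup is isotypic, and abelian normal subgroups consist of scalars. Consequently the Fitting subgroup $F$ has class at most $2$, the group $[F,F]$ consists of scalars, and so does the centralizer of the generalized Fitting subgroup $F^*$.

Note that $\rk([g,x]-1)\leq2\rk(g-1)$, and that a scalar $z\neq1$ has $z-1$ invertible. So there is $x\in F^*$ with $h=[g,x]\neq1$. There is then an element $y$, lying in $F$ or in a component $E$ of $G$, with $h'=[h,y]\neq1$. The element $h'$ is not scalar. If $y\in F$ then $h'\in[F,F]$, which is impossible. Hence $h'$ is a noncentral element of the quasisimple group $E$.

The group $E$ is generated by at most $\log_2|E|$ conjugates of $h'$. It has no nonzero fixed vectors, because $U$ is isotypic for $F^*$. Thus
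\[
4\kappa\log_2|E|\geq1.
\]
By the classification of finite simple groups and the bounds of Landazuri and Seitz \cite{LS}, either $\log_2|E|=O(L^2)$ or $E/Z(E)$ is an alternating group $A_m$. For small $c_0$ only the second case is possible. As $\log_2|E|\leq m^2$, we get $m\geq L^3/(2\sqrt{c_0}\,\eta)$. By Schur's theorem, a faithful module of the double cover of $A_m$ has dimension at least $2^{\lfloor(m-2)/2\rfloor}$. So $E=A_m$.

The simple constituent of $U|_E$ occurs in a Specht module $S^\lambda$ with $\dim S^\lambda\leq2^{L+1}$. Transposing $\lambda$ if necessary, we have $\lambda_1\geq\sqrt m\geq2L+4$. Write $\lambda=(m-j,\nu)$, where $j=|\nu|\geq1$. For a partition $(a,\pi)$ with $|\pi|\leq a$, counting the standard tableaux whose first row begins with $1,\dots,|\pi|$ gives
\[
\dim S^{(a,\pi)}\geq\binom a{|\pi|}\dim S^{\pi}.
\]
If $j\geq L+2$, apply this with $a=\lambda_1$ and $\pi\subset\nu$ of size $\lfloor L\rfloor+2$. Since dimensions increase under inclusion of partitions, we obtain $\dim S^\lambda>2^{L+1}$, a contradiction. Thus $j<L+2$, and in particular $S^\lambda$ is simple over $A_m$. It embeds in the module $I$ induced from the representation $1\ot S^\nu$ of $S_{m-j}\times S_j$, and
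\[
\frac{\dim I}{\dim S^\lambda}\leq\binom mj\Big/\binom{m-j}j\leq\exp(2j^2/m).
\]

The conjugates of $E$ generate a normal subgroup $A_m^t$ of $G$, and the restriction of $U$ to it is a multiple of $(S^\lambda)^{\ot t}$. In particular $t\leq L$. The conjugation map $G\to S_m\wr S_t$ makes $(S^\lambda)^{\ot t}\subset I^{\ot t}$ into $G$-modules. By Gallagher's theorem \cite[Corollary 6.17]{Is}, $U\cong(S^\lambda)^{\ot t}\ot U'$ for some $G$-module $U'$. The module $W=I^{\ot t}\ot U'$ has blocks indexed by the $t$-tuples of $j$-element subsets of $\{1,\dots,m\}$, and no block is $G$-stable. For small $c_0$ one has $\dim W/\dim U\leq\exp(2tj^2/m)\leq1+\eta$. So $U$ is $\eta$-imprimitive, a contradiction.
\end{proof}

\subsection{}\label{setup}
For the rest of this section $\cC$ is a simple integral modular category which is not pointed. Its only invertible object is $\one$.

For simple objects $Y,Z\neq\one$ put $s(Y,Z)=\Tr(m_{Y,Z})/d_Yd_Z$. This is a convex combination of roots of unity, and
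\[
|s(Y,Z)|<1.
\]
Otherwise $m_{Y,Z}$ would be scalar, and $Y$ would centralize $Z\ot Z^*$, which generates $\cC$.

Fix a simple object $X\neq\one$. Put $d=d_X\geq2$, $P=X\ot X^*$ and $R=P^{\ot\ell}$. Evaluating the characters of the Grothendieck algebra, which are given by the $S$-matrix, one sees that
\[
\lim_{\ell\to\infty}\frac{[R]}{d_R}=\omega:=\frac1{\dim\cC}\sum_{Y\in\Irr(\cC)}d_Y[Y].
\]

For an object $A$, let $e_A$ be the projection onto its $\one$-isotypic component. Let $E_A$ be the partial trace over a last tensor factor $A$, divided by $d_A$. Let $f$ be the Jones idempotent $d_R^{-1}\,\mathrm{coev}\circ\mathrm{ev}$ of $R\ot R^*=P^{\ot2\ell}$. Then $fxf=E_R(x)f$ for every endomorphism $x$ of an object $A\ot R$.

\begin{lem}\label{gate}
If $\ell$ is large, then for all objects $A$ and $B$ there is a pure braid $\gamma$ on $A\ot B\ot P^{\ot2\ell}$, in which $A$ and $B$ are single strands, with the following properties.
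\begin{enumerate}
\item $\gamma$ commutes with $e_A$ and $e_B$ and is the identity on their images.
\item Put $\eps=e_P^{\ot2\ell}$. If a vector $v\neq0$ in a module over $\End(A\ot B\ot P^{\ot2\ell})$ satisfies $e_Av=e_Bv=0$ and $\eps v=v$, then $\eps\gamma v\neq\gamma v$.
\end{enumerate}
\end{lem}
\begin{proof}
A braid on the last $4\ell$ strands turns nested cups into adjacent cups, and so conjugates $f$ to $\eps$. It is therefore enough to prove the lemma with $f$ in place of $\eps$. Take $\gamma=m_{B,R}^{-1}\,m_{A,B}\,m_{B,R}$. Property (1) follows from naturality.

Let $A,B\neq\one$ be simple. In the diagram of $E_R(\gamma)$ the closed $R$-strand is an unknotted circle, through which the $B$-strand passes twice in opposite directions. A circle labelled by $\omega$ projects the strands passing through it onto their $\one$-isotypic component \cite[Section 3.1]{BK}. Here it cuts off a closed $B$-loop around $A$, with the factor $d_B^{-1}$. Hence $E_R(\gamma)\to s(A,B)$ as $\ell\to\infty$, and similarly $E_R(\gamma^{-1})\to\overline{s(A,B)}$. So for large $\ell$ the operator $1-E_R(\gamma^{-1})E_R(\gamma)$ is invertible. By naturality it is invertible on $\ker e_A\cap\ker e_B$ for arbitrary $A$ and $B$.

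If $fv=v$ and $f\gamma v=\gamma v$, then $v=f\gamma^{-1}f\gamma fv=E_R(\gamma^{-1})E_R(\gamma)v$. This proves (2).
\end{proof}

\subsection{}\label{notation}
Fix $\ell$ so large that Lemma \ref{gate} holds and $R$ contains every simple object. For $n$ large put
\[
T=P^{\ot n},\qquad\bV=\bigoplus_{Y\in\Irr(\cC)}\Hom(Y,T)^{\oplus d_Y}.
\]
The trace on $\bV$ of an endomorphism of $T$ is its categorical trace, and $\dim\bV=d^{2n}$. Let $G$ be the image of $PB_{2n}$ in $GL(\bV)$. \emph{We assume, aiming at a contradiction, that $G$ is finite for all $n$.}

The \emph{size} of a vector space $F$ is $|F|=\dim F/\dim\bV$, and for an operator we write $\|x\|=|\im x|$. A quantity is \emph{negligible} if it is $O(e^{-cn})$ for some $c>0$. All implied constants are independent of $n$.

Say that $F$ is \emph{$\eta$-stable} under $x$ if $|F+xF|\leq|F|+\eta$. In this case $|yxF|\leq|yF|+\eta$ for every $y$. These errors add under sums and products of operators. If $F$ is stable under some $x'$ with $\|x-x'\|\leq\eta$, then it is $\eta$-stable under $x$.

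A braid on $2n$ strands identifies $T$ with another product of $n$ copies of $X$ and $n$ copies of $X^*$. It also identifies the corresponding spaces $\bV$ and groups $G$. We call this a \emph{rearrangement} of $T$. A \emph{cable} is a set of consecutive strands in a rearrangement. For a cable $A$ put
\[
N_A=\{g\in G\;|\;ge_A=e_Ag=e_A\}.
\]

A \emph{string} is a cable of the form $P^{\ot n'}$ with $n'\geq n/2$. Its pairs of adjacent strands give Temperley--Lieb idempotents $e_1,\dots,e_{2n'-1}$, with $e_ie_{i\pm1}e_i=d^{-2}e_i$. The idempotents $\eps_j=e_{2j-1}$ commute. For the normalized trace they are independent, and each has mean $d^{-2}$. A \emph{pattern of length $k$} is a product
\[
w=\prod_{i\in I}(1-\eps_i)\prod_{j\in J}\eps_j,\qquad I\cap J=\emptyset,\quad \#I+\#J=k.
\]

\begin{lem}\label{zeroone}
Let $w$ be a pattern of length $k\leq(\log n)^2$ in a string. Suppose that $F\subset\bV$ is $\eta$-stable under all the $e_i$ of the string, and that $|wF|\leq\eta$. Then $|F|$ is at most $O(n^{k+2}\eta)$ plus a negligible quantity.
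\end{lem}
\begin{proof}
The unital algebra generated by $e_{2j-1},e_{2j},e_{2j+1}$ is semisimple, since $d\geq2$. In each of its simple modules the commuting idempotents $\eps_j$ and $\eps_{j+1}$ have the same rank. So the algebra contains an invertible element $\sigma_j$ which interchanges them by conjugation. It commutes with the other $\eps_i$, and it can be taken to be a fixed polynomial in the three generators.

Every pattern $w'$ with the same $\#I$ and $\#J$ as $w$ has the form $\sigma^{-1}w\sigma$, where $\sigma$ is a product of at most $n^2$ of the $\sigma_j$. Hence $|w'F|=O(n^2\eta)$. There are at most $n^k$ such patterns, so $|F|\leq|Z|+O(n^{k+2}\eta)$, where $Z$ is their common kernel. On each joint eigenspace of the $\eps_j$ in $Z$, either fewer than $k$ eigenvalues equal $1$ or fewer than $k$ equal $0$. So $|Z|\leq2n^k(1-d^{-2})^{n/2-k}$, which is negligible.
\end{proof}

\begin{lem}\label{stable}
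Let $w$ be a pattern of length at most $(\log n)^2$ in a string. If $F\subset\bV$ is stable under the pure braid group of the string and $F\cap\im w=0$, then $|F|$ is negligible.
\end{lem}
\begin{proof}
Fix $i$, and rearrange the string as $B\ot Y_1\ot\cdots\ot Y_t$, where $e_B=e_i$ and $t\geq n-2$. Let $a_j$ be the pure braid in which $B$ passes over $Y_1,\dots,Y_{j-1}$, encircles $Y_j$, and returns the same way. These braids generate a finite group $H\subset N_B$. Put $b_j=(1+a_j)/2$ and $b=b_t\cdots b_1$, and let $*$ be the usual involution of $\C H$.

Consider the part of $\bV$ cut out by the $Z$-isotypic component of $B$, for a simple object $Z\neq\one$. On it the normalized partial trace of $b_j^*b_j$ over $Y_j$ is the scalar $(1+\mathrm{Re}\,s(Z,Y_j))/2$. By \ref{setup} this lies between $0$ and a constant $\theta<1$. Taking partial traces over $Y_t,\dots,Y_1$ in turn, we find that the trace of $b^*b$ on $\ker e_B$ is at most $\theta^t\dim\bV$.

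The operator $b^*b$ is positive semidefinite for an $H$-invariant inner product, and it is the identity on $H$-fixed vectors. So the averaging idempotent $p$ of $H$ satisfies $\|p-e_i\|\leq\theta^t$. As $p$ preserves $F$, the space $F$ is $\theta^t$-stable under each $e_i$. Hence it is $(\log n)^2\theta^t$-stable under $w$. Since $F\cap wF=0$, this gives $|wF|\leq(\log n)^2\theta^t$. Now apply Lemma \ref{zeroone}.
\end{proof}

\begin{lem}\label{large}
Let $A$ be a cable of at most $2\ell+1$ strands, and let $D$ be a fixed power of $n$. The sum $F$ of all simple $N_A$-submodules of $\ker e_A$ of dimension at most $D$ has negligible size.
\end{lem}
\begin{proof}
Rearrange $T$ so that it begins with $A$, followed by a string $P^{\ot n'}$ with $n'\geq n-2\ell-1$. We first show that for each $e_i$ of this string there is an idempotent $q_i\in\C N_A$ with
\[
\|(q_i-e_i)(1-e_A)\|\leq\delta,\qquad\delta\text{ negligible}.
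\]
Rearrange further as $A\ot B\ot P^{\ot(n'-1)}\ot\cdots$, with $e_B=e_i$. Let $H$ be generated by the conjugates of the braid $\gamma$ of Lemma \ref{gate} under the pure braid group of $P^{\ot(n'-1)}$. Then $H\subset N_A\cap N_B$. The space of $H$-fixed vectors in $\ker e_A\cap\ker e_B$ is stable under that pure braid group, and by Lemma \ref{gate} it meets $\im\eps$ trivially. By Lemma \ref{stable} its size is negligible. So we may take for $q_i$ the averaging idempotent of $H$.

Put $x_j=q_{4j-3}$ and $y_j=q_{4j-2}$ for $1\leq j\leq n/3$. Consider the relations
\[
x_jy_jx_j=d^{-2}x_j,\qquad y_jx_jy_j=d^{-2}y_j,
\]
together with the relations saying that elements with different indices commute. On $\ker e_A$ each of these $O(n^2)$ relations holds up to an operator whose image has size $O(\delta)$.

Decompose $F$ into simple modules. A relation that fails on one of them does so with rank at least $1$. So the summands on which some relation fails have total size $O(Dn^2\delta)$. Let $F'$ be the sum of the others.

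Wherever the relations hold, $x_j$ and $y_j$ have the same rank and their images meet trivially. Thus multiplying a product of other $x_i$ by $x_j$ at least halves its rank. With $k=\lfloor\log_2D\rfloor+1$, it follows that every product of $k$ distinct $x_j$ vanishes on $F'$. Hence $|wF'|\leq k\delta$ for every product $w$ of $k$ distinct idempotents $e_{4j-3}$. There are at most $n^k$ such products, and $k=O(\log n)$. As in the proof of Lemma \ref{zeroone}, their common kernel has negligible size. Therefore so does $F'$.
\end{proof}

\begin{prop}\label{primitive}
Let $\eta=n^{-2\ell-5}$. In a decomposition of $\bV$ into simple $G$-modules, the $\eta$-imprimitive summands have total size $O(1/n)$.
\end{prop}
\begin{proof}
Enlarge each $\eta$-imprimitive summand to a module $W$ as in the definition, and regard each other summand as a single block. This gives a $G$-module $\bW=\bV\oplus\bV'$ with $|\bV'|\leq\eta$, which is a direct sum of blocks permuted by $G$. Extend each $e_A$ by zero on $\bV'$. We must show that the blocks which are not $G$-stable have total size $O(1/n)$.

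Let $A$ be a cable of at most $2\ell+1$ strands. Let $p_A$ be the averaging idempotent of $N_A$ on $\bW$, and let $F_A$ be the sum of the blocks that are not $N_A$-stable. Define $x_A$ to be $p_A$ on the $N_A$-stable blocks and zero on $F_A$. Then $x_A$ preserves every block. We claim that
\[
\|x_A-e_A\|=O(\eta).
\]
By Lemma \ref{large}, applied to the trivial submodules, $\|p_A-e_A\|=O(\eta)$. It remains to bound the space of $N_A$-fixed vectors in $F_A$.

Let $\mathcal O$ be an $N_A$-orbit of blocks, with span $W_{\mathcal O}$, and let $\nu$ be the dimension of the fixed space in $W_{\mathcal O}$. Then $W_{\mathcal O}$ contains $\nu$ copies of the permutation module $\C\mathcal O$. If $\#\mathcal O>1/\eta$, this gives $\nu\leq\eta\dim W_{\mathcal O}$. If $1<\#\mathcal O\leq1/\eta$, then $W_{\mathcal O}$ contains a direct sum of at least $\nu$ nontrivial simple modules of dimension less than $1/\eta$. By Lemma \ref{large}, all such submodules of $\bW$ together have size $O(\eta)$. This proves the claim.

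Now take a rearrangement $Y\ot Y'\ot P^{\ot(n-2)}\ot\cdots$ of $T$, where $Y$ and $Y'$ are single strands. Let $R$ be formed by the first $\ell$ copies of $P$, and let $A$ be either $R$ or $Y'\ot R$. By the claim, $F=F_A\cap\bV$ is $O(\eta)$-stable under the $e_i$ of the string, and $|e_AF|=O(\eta)$.

Since $A$ contains $\one$, the partial trace $E_R(e_A)$ is a positive scalar. So $fe_Af$ is a nonzero multiple of $f$. The idempotent $f$ is a multiple of a word in the $e_i$, and for $w=\eps_1\cdots\eps_{2\ell}$ the product $wfw$ is a nonzero multiple of $w$. Thus $w$ is a multiple of $wfe_Afw$, and $|wF|=O(\eta)$. Lemma \ref{zeroone} gives
\[
|F_A|\leq|F|+\eta=O(n^{2\ell+2}\eta).
\]

By the hexagon axiom, $m_{Y,Y'\ot R}\in N_{Y'\ot R}$ is the product of $m_{Y,Y'}$ and an element of $N_R$. So the blocks moved by $m_{Y,Y'}$ have total size $O(n^{2\ell+2}\eta)$. Each of the $n(2n-1)$ standard generators of $PB_{2n}$ is $m_{Y,Y'}$ in a rearrangement of this kind. Hence the blocks that are not $G$-stable have total size $O(n^{2\ell+4}\eta)=O(1/n)$.
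\end{proof}

The next lemma uses iterated commutators to test several conditions at once, a device familiar from Brunnian braids and from Barrington's theorem \cite{Ba}.

\begin{lem}\label{brunnian}
Suppose that $k\geq2$ and $(2\ell+1)k\leq n$. Let $M_k$ be the group of those elements of $G$ which commute with $\eps_1,\dots,\eps_k$ and are the identity on their images. There is a pattern $w$ in the string $T$, of length at most $(2\ell+1)k$, such that no nonzero vector of $\im w$ is fixed by $M_k$.
\end{lem}
\begin{proof}
Braids of the $n$ copies of $P$ normalize $G$ and permute the $\eps_j$ by conjugation. So Lemma \ref{gate} gives an element $\gamma(a,b;J)\in G$ for any two distinct indices $a,b$ and any set $J$ of $2\ell$ further indices. It commutes with $\eps_j$ for $j\notin J$. It has the properties of that lemma with $\eps_a$, $\eps_b$ and $\eps_J=\prod_{j\in J}\eps_j$ in place of $e_A$, $e_B$ and $\eps$.

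Choose disjoint sets $J_2,\dots,J_k$, each consisting of $2\ell$ indices greater than $k$, and put
\[
w=(1-\eps_1)\cdots(1-\eps_k)\,\eps_{J_2}\cdots\eps_{J_k}.
\]
Let $0\neq v\in\im w$. For $i=2,\dots,k$ we construct $h_i\in M_i$ which commutes with $\eps_j$ for all $j\notin J_2\cup\dots\cup J_i$ and satisfies $\eps_{J_i}h_iv\neq h_iv$. Then $h_kv\neq v$, as required.

Take $h_2=\gamma(1,2;J_2)$. Given $h_i$, choose $a\in J_i$ with $v'=(1-\eps_a)h_iv\neq0$. Put $J=J_{i+1}$, $\gamma=\gamma(a,i+1;J)$ and
\[
h_{i+1}=h_i^{-1}\gamma h_i\gamma^{-1}.
\]
Both $h_i$ and $\gamma$ commute with $\eps_1,\dots,\eps_{i+1}$, and on the image of each of these idempotents one of the two is the identity. So $h_{i+1}\in M_{i+1}$, and it commutes with the required $\eps_j$.

Since $\eps_av=v$, we have $\gamma^{-1}v=v$. Further, $\gamma h_iv=\eps_ah_iv+\gamma v'$, and the first term is fixed by $\eps_J$. The vector $v'$ is killed by $\eps_a$ and $\eps_{i+1}$ and is fixed by $\eps_J$. By Lemma \ref{gate},
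\[
(1-\eps_J)h_{i+1}v=h_i^{-1}(1-\eps_J)\gamma v'\neq0.\qedhere
\]
\end{proof}

\begin{thm}\label{pointed}
Let $\cC$ be a simple integral modular category. If all its pure braid group representations have finite image, then $\cC$ is pointed.
\end{thm}
\begin{proof}
Suppose not, and keep the notation above. Put $\eta=n^{-2\ell-5}$, $L=2n\log_2d$ and $k=\lceil C\log n\rceil$, where $C$ is a large constant. Decompose $\bV$ into simple $G$-modules. Each summand is of at least one of the following three kinds.

The summands on which $M_k$ acts trivially form a $G$-submodule. By Lemmas \ref{brunnian} and \ref{stable}, its size is negligible.

The $\eta$-imprimitive summands have total size $O(1/n)$, by Proposition \ref{primitive}.

In any other summand $U$, the space of $M_k$-fixed vectors has codimension at least $c_0\eta^2L^{-6}\dim U$, by Lemma \ref{group}. On the other hand, $M_k$ fixes $\im\eps_1+\dots+\im\eps_k$, which has codimension $(1-d^{-2})^k\dim\bV$ in $\bV$. So these summands have total size at most
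\[
c_0^{-1}\eta^{-2}L^6(1-d^{-2})^k.
\]
If $C$ is large enough, this tends to $0$ as $n\to\infty$.

All three sizes tend to $0$, although $|\bV|=1$. This is a contradiction.
\end{proof}

\section{Solvability and normal Hopf subalgebras}\label{solv}

\subsection{}\label{closure}
A fusion category is \emph{solvable} if it is Morita equivalent to one obtained from $\mathrm{Vec}$ by successive extensions by cyclic groups \cite{ENO2}. By \cite[Proposition 4.5]{ENO2}, solvability is preserved by Morita equivalence, Deligne products and passage to fusion subcategories. It is also preserved by extensions and equivariantizations by solvable groups. By the same proposition, a solvable fusion category other than $\mathrm{Vec}$ has a nontrivial invertible object.

\begin{thm}\label{main}
Every fusion category of odd dimension is solvable.
\end{thm}
\begin{proof}
First let $\cC$ be modular, and argue by induction on its dimension. If $\cC$ is pointed, it is an extension of $\mathrm{Vec}$ by an abelian group, so it is solvable. Otherwise, by Theorems \ref{propF} and \ref{pointed}, $\cC$ has a fusion subcategory $\cD$ different from $\mathrm{Vec}$ and $\cC$. Let $\cD'$ be its centralizer. The dimensions of all fusion subcategories divide $\dim\cC$, so they are odd.

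If $\cD\cap\cD'=\mathrm{Vec}$, then $\cD$ and $\cD'$ are modular and $\cC\cong\cD\boxtimes\cD'$ \cite{Mu}. Both factors are solvable by induction, and so is $\cC$.

Otherwise $\cD\cap\cD'$ is a nontrivial symmetric category of odd dimension. By Deligne's theorem it is the Tannakian category of representations of a nontrivial group $G$ of odd order. By the Feit--Thompson theorem $G$ is solvable. The category $\cC$ is a $G$-equivariantization of a $G$-extension of a modular category of dimension $\dim\cC/|G|^2$ \cite[Section 4.4]{DGNO}. The latter is solvable by induction, and so is $\cC$ by \ref{closure}.

Now let $\cC$ be any fusion category of odd dimension. Its center is modular of dimension $(\dim\cC)^2$, hence solvable. The center is Morita equivalent to $\cC\boxtimes\cC^{\mathrm{op}}$, which contains $\cC$. By \ref{closure}, $\cC$ is solvable.
\end{proof}

Together with \cite[Corollary 4.1]{CCP}, the theorem also proves \cite[Conjecture 4.2]{CCP}:

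\begin{cor}
A modular category whose dimension is an integer not divisible by $4$ is solvable.
\end{cor}

For Hopf algebras we obtain the following.

\begin{thm}\label{hopf}
Let $H$ be a semisimple Hopf algebra of odd dimension greater than $1$.
\begin{enumerate}
\item The category of finite dimensional $H$-modules is solvable.
\item $H$ has a Hopf subalgebra and a quotient Hopf algebra which are group algebras of groups of prime order.
\item If $H$ is factorizable, then it has a central grouplike element of prime order. In particular it has a normal Hopf subalgebra other than $\C$ and $H$, unless its dimension is prime.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is a case of Theorem \ref{main}. By \ref{closure}, $H$ then has a nontrivial one dimensional module. So $H^*$ has a grouplike element of prime order, and dualizing the Hopf subalgebra that it generates gives the quotient in (2). The same argument for $H^*$ gives the Hopf subalgebra.

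If $H$ is factorizable, its category of modules is modular. Let $J$ be an invertible object of prime order $p$. The double braiding with $J$ defines a tensor automorphism of the identity functor whose $p$-th power is trivial. It is nontrivial because the braiding is nondegenerate. Such an automorphism is the action of a central grouplike element of order $p$, and this element generates a normal Hopf subalgebra of dimension $p$.
\end{proof}

\begin{rem}
By \cite{Bu}, the central grouplike elements of $H$ form the intersection of the centers $\mathrm z_\chi$ of its irreducible characters. So (3) says that this intersection is nontrivial. For arbitrary $H$ of odd dimension, the quotient in (2) has a left kernel in the sense of \cite{Bu2}, which is a normal left coideal subalgebra of prime index. It need not be a Hopf subalgebra, since the simple Hopf algebras of \cite{GN} include one of dimension $3^2\cdot7^2$. The same example shows that factorizability cannot be omitted from (3).
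\end{rem}

\end{document}
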